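\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,tabularx}
\usepackage[colorlinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\M}{\mathcal M}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}
\newcommand{\X}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\bS}{\mathbb S}
\newcommand{\bU}{\mathbb U}
\newcommand{\bV}{\mathbb V}
\newcommand{\bH}{\mathbb H}
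\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\AJ}{\operatorname{AJ}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}

\begin{document}

\title{Infinite torsion in the integral Chow ring of $\M_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the integral Chow ring of $\M_g$ is not finitely generated when $g$ is large: over any algebraically closed field of characteristic zero, it has infinitely many torsion classes in each degree above the dimension. For $\oM_{g,n}$ there is infinite torsion as soon as $g\geq2$ and $g+n\geq12$. The classes come from Heegner cycles on $\M_{1,11}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Ever since Mumford's paper \cite{Mum}, one of the aims of intersection theory on moduli of curves has been to describe Chow rings by generators and relations. With \emph{integral} coefficients \cite{EG}, this has been done for $\oM_{0,n}$ \cite{Keel}, for $\M_2$, $\oM_2$ and $\oM_{2,1}$ \cite{Vis,ELar,DLPV}, for $\oM_{1,n}$ with $n\leq6$ \cite{BDL1,BDL2}, for $\M_{1,n}$ with $n\leq10$ \cite{Bis1}, and recently for $\M_3$ \cite{Bis2}. Each time the ring is finitely generated, and much of its interest lies in its torsion. One may hope that the torsion, or the Chow ring modulo a prime, stays under control in every genus, as it does in cohomology.

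We show that it does not. Over any algebraically closed field of characteristic zero, $\Qb$ included, the following hold.

\begin{mainthm}[Theorem \ref{thm:smooth}]\label{A}
There is an integer $g_0$ with the following property. For every $g\geq g_0$, every prime $\ell$ with $11\leq\ell\leq\frac12\sqrt g$, and every $j>3g-3$, the groups $A^j(\M_g)[\ell]$ and $A^j(\M_g)/\ell$ are infinite. In particular, $A^*(\M_g)$ is a finitely generated ring for only finitely many $g$.
\end{mainthm}

\begin{mainthm}[Theorem \ref{thm:tails}]\label{B}
If $g\geq2$ and $g+n\geq12$, then $A^j(\oM_{g,n})$ has infinite $2$-torsion and infinite $3$-torsion for all large $j$.
\end{mainthm}

\begin{mainthm}[Propositions \ref{prop:genusone} and \ref{prop:stable}, Theorem \ref{thm:open}]\label{C}
In each of the following cases, $A^i(\X)/\ell$ is infinite for every prime $\ell$, and $A^i(\X)$ has infinite rank modulo algebraic equivalence:
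\begin{enumerate}
\item $\X=\M_{1,n}$ or $\oM_{1,n}$, with $n\geq11$ and $i=6$;
\item $\X=\oM_{g,n}$, with $g>\binom{m+1}2$ and $i=m+6$, where $m=\max(1,11-n)$;
\item $\X=\M_{g,n}$, with $n\geq10$, $g$ larger than an absolute constant, and $i=g+5$.
\end{enumerate}
\end{mainthm}

Theorem \ref{C} covers all but finitely many $\oM_{g,n}$ of positive genus. For instance, it applies to $A^{17}(\oM_g)$ for all $g\geq67$. Its bounds for $\oM_{1,n}$ and $\oM_{2,n}$ are optimal, since the rational Chow rings are tautological for $n\leq10$ and $n\leq9$ respectively \cite{Bel,CL}. We do not compute $g_0$. Our argument for the unpointed $\M_g$ says nothing about the primes below $11$, nor about rational coefficients.

\subsection{Transporting Heegner cycles}
The proof of Theorem \ref{A} has three ingredients. The first is a criterion which turns a statement in cohomology into one about Chow groups (Theorem \ref{thm:criterion}). If a correspondence sends the class of Ramanujan's cusp form $\Delta$ to a nonzero class on a smooth stack, proper or not, then one of the Chow groups of that stack is infinite modulo every prime.

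The second ingredient is the geometric heart of the paper: such a class exists on the \emph{open} stack $\M_{h,10}$ for all large $h$ (Theorem \ref{thm:open}). The correspondence is a space of covers of elliptic curves. To see that the class is not supported on the boundary, we restrict it to curves of geometric genus two with $h-2$ nodes. There it becomes the class of a Humbert surface with coefficients in a local system, and distinct Humbert surfaces give almost orthogonal classes as $h$ grows.

The last ingredient is the locus in $\M_g$ of cyclic covers of degree $\ell$ of curves of genus $h$. Branch points with different local monodromies behave like distinct markings, and for $\ell\geq11$ there are at least ten kinds of them. The top Chern class of the normal bundle of this locus is not a zero-divisor modulo $\ell$, so our cycles survive in $\M_g$.

\subsection{Relation to other work}
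Over $\C$, it is well known that odd cohomology forces the rational Chow ring of $\oM_{g,n}$ to be uncountable; see the survey \cite{HLar}. That argument gives no information on torsion, on Chow groups modulo $\ell$, or on cycles over $\Qb$.

Schoen \cite{Sch86} discovered that complex multiplication cycles produce Griffiths groups of infinite rank; for higher weights see \cite{Bes,Lil}. The rank statement in Theorem \ref{C}(1) is a level one variant of these results. Infinite Chow groups modulo $\ell$ were first found by Schoen \cite{Sch02}, using a theorem of Bloch and Esnault \cite{BE}. Totaro \cite{Tot} treated all primes over $\C$, and Scavia \cite{Sca} almost all primes over $\Qb$. Section \ref{sec:criterion} follows their strategy, in a form suited to open varieties and arbitrary reduction; the use of reduction to finite fields there is inspired by \cite{Sch99}. Multiplying by a torsion class to obtain infinite torsion is an idea of \cite{Sch00}; see also \cite{Schr}.

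Covers of elliptic curves were used to produce non-tautological classes by Graber and Pandharipande \cite{GP}, and on the open moduli space by van Zelm \cite{vZ}. We borrow their method of restricting to a boundary stratum. Petersen \cite{Pet} computed the cohomology of local systems on $\A_2$, in which the motive of $\Delta$ appears through Yoshida lifts. We need explicit representatives, which are cycles with coefficients in the manner of \cite{FM}. Attaching tails to propagate odd cohomology goes back to Pikaart \cite{Pik}. The argument with the top Chern class is Duflot's \cite{Duf}, and it also underlies the patching technique of \cite{DLPV,BDL2}.

\subsection{Conventions}
We work over $\Qb\subset\C$. This is enough: by spreading out and specialising, base change to a larger algebraically closed field is injective on Chow groups, also modulo $\ell$ and modulo algebraic equivalence. A \emph{smooth stack} is a smooth, separated Deligne--Mumford quotient stack with quasi-projective coarse space. Chow groups are the integral ones of \cite{EG}. Cohomology has complex coefficients unless others are shown. Galois cocycles are continuous.

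\begin{table}[hbt]
\caption{Notation.}
\begin{tabularx}{\textwidth}{@{}p{0.2\textwidth}X@{}}
\toprule
$\E^{10}$ & tenth fibre power of the universal elliptic curve $\E\to\M_{1,1}$\\
$\bU$, $\bS$ & the local system $H^1$ of the fibres of $\E$, and $\Sym^{10}\bU$\\
$\gamma$, $V$ & the cohomology class and the Galois representation of $\Delta$ (\S\ref{sec:delta})\\
$G_K$, $\mathbf H$ & the absolute Galois group of $K$, and $\varinjlim_L H^1(G_L,V)$ over number fields $L$\\
$\bV_b$ & the local system of highest weight $(b+10,b)$ on $\A_2$\\
$\N_d$, $\eta_d$ & a Humbert surface and its class with coefficients (\S\ref{sec:humbert})\\
$\psi_i$ & first Chern class of the cotangent line at the $i$-th marking\\
\bottomrule
\end{tabularx}
\end{table}

\section{Ramanujan's cusp form and infinite Chow groups}\label{sec:criterion}

This section contains our criterion, which is stated in \S\ref{sec:delta}. In \S\ref{sec:norm} we show that Abel--Jacobi classes are bounded for a suitable norm, and in \S\ref{sec:heegner} that those of Heegner cycles span a space of infinite dimension. The two facts are combined in \S\ref{sec:proofcriterion}.

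\subsection{$\Delta$-classes}\label{sec:delta}
Let $\varepsilon$ be the projector for the character of $\{\pm1\}^{10}\rtimes S_{10}$ which is $-1$ on inversions and transpositions. It cuts out $\bS[-10]$ from the relative cohomology of $\E^{10}$, so $H^1_c(\M_{1,1},\bS)\subset H^{11}_c(\E^{10})$. By Eichler--Shimura theory \cite{Del}, this space has dimension $3$. It has a line of weight $0$, and the quotient $\mathsf S_{12}$ has Hodge types $(11,0)$ and $(0,11)$. Let $\gamma$ generate $F^{11}H^1_c(\M_{1,1},\bS)$. It is the class of the holomorphic $11$-form defined by $\Delta$, and $\int\gamma\cup\bar\gamma\neq0$.

Fix a prime $\ell$, and let $V$ be the $\ell$-adic realisation of $\mathsf S_{12}(6)$. We use two facts about it.
\begin{itemize}
\item Its Hodge--Tate decomposition is $V\otimes\C_\ell\simeq\C_\ell(6)\oplus\C_\ell(-5)$ \cite{Fal}.
\item The image of Galois contains an open subgroup of $\SL_2(\Z_\ell)$ \cite{Ser1}. Hence, for every number field $K$, the representation $V$ of $G_K$ is irreducible and has no nonzero invariants under the closed second derived subgroup $G_K''$.
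\end{itemize}

\begin{definition}
A \emph{$\Delta$-class} on a smooth stack $\X$ is a class of the form
\[\Gamma_*\gamma=\mathrm{pr}_{2*}(\Gamma\cdot\mathrm{pr}_1^*\gamma)\in H^{2i-1}(\X),\qquad\Gamma\in A^{i+5}(\E^{10}\times\X)_\Q.\]
\end{definition}

The pushforward makes sense because $\gamma$ has compact support. Pullbacks and proper pushforwards of $\Delta$-classes are $\Delta$-classes. Taking the closure of $\Gamma$, we see that $\Delta$-classes extend from open substacks.

We call a class in $H^k(\X)$ \emph{pure} if it lies in the lowest weight part $W_k$. Let $\cZ\subset\X$ be closed, and let $\widetilde\cZ\to\cZ$ be proper and surjective with smooth source. We recall from \cite{Hodge}:
\begin{enumerate}
\item[(P1)] pure classes on $\X\smallsetminus\cZ$ extend to pure classes on $\X$;
\item[(P2)] a pure class on $\X$ which vanishes on $\X\smallsetminus\cZ$ is the pushforward of a pure class on $\widetilde\cZ$;
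\item[(P3)] a pure class divisible by a divisor class $\psi$ is the product of $\psi$ and a pure class.
\end{enumerate}
A $\Delta$-class of degree $2i-1$ is pure of Hodge type $(i+5,i-6)$. By (P2), if it is nonzero, it stays nonzero after removing a closed substack of codimension greater than $i-6$.

\begin{theorem}\label{thm:criterion}
Suppose that a smooth stack $\X$ has a nonzero $\Delta$-class of degree $2i-1$. Then $A^i(\X)/\ell$ is infinite for every prime $\ell$, and $A^i(\X)$ has infinite rank modulo algebraic equivalence.
\end{theorem}

The proof is given in \S\ref{sec:proofcriterion}. We will pass from quotients to torsion as follows.

\begin{lemma}\label{lem:torsion}
Let $\X$ be a smooth stack and $j>\dim\X$. If $A^j(\X)/\ell$ is infinite, so is $A^j(\X)[\ell]$.
\end{lemma}
\begin{proof}
There is a finite flat cover of $\X$ by a scheme \cite{KV}, and its degree kills $A^j(\X)$. If a group of finite exponent has finite $\ell$-torsion, then its $\ell$-primary part is finite.
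\end{proof}

\subsection{A norm on Galois cohomology}\label{sec:norm}
Let $X$ be smooth and projective over a field $F$ of characteristic zero, and put $H=H^{2i-1}(X_{\overline F},\Z_\ell(i))$. Let $z$ be a homologically trivial cycle of codimension $i$, defined over a finite extension $L$. Choose $u\in H^{2i-1}(X_{\overline F}\smallsetminus|z|,\Z_\ell(i))$ with residue $z$. The cocycles $\sigma\mapsto\sigma u-u$ obtained in this way are the representatives of the Abel--Jacobi class $\AJ(z)\in H^1(G_L,H)$. Up to sign, this is the class given by the Hochschild--Serre spectral sequence; it respects rational equivalence and correspondences \cite[\S9]{Jan}.

Now let $F$ be finite over $\Q_\ell$. By Tate's theorem \cite{Tate}, $H^0(G_L,\C_\ell(-5))=H^1(G_L,\C_\ell(-5))=0$. So for each cocycle $c\colon G_L\to\C_\ell(-5)$ there is a unique $x(c)$ with $c(\sigma)=\sigma x(c)-x(c)$, and it does not change when $L$ is enlarged.

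\begin{lemma}\label{lem:local}
Let $\lambda\colon H\to\C_\ell(-5)$ be linear and $G_F$-equivariant. Then $x(\lambda\circ c)$ is bounded as $c$ ranges over the $H$-valued cocycles representing Abel--Jacobi classes, over all finite extensions of $F$.
\end{lemma}
\begin{proof}
After enlarging $F$, there is an alteration $\pi\colon X'\to X$ such that $X'$ has a projective, strictly semistable model \cite[Theorem 6.5]{dJ}. Replacing $(X,\lambda,c)$ with $(X',\lambda\pi_*/\deg\pi,\pi^*c)$, we may assume that $X$ has such a model. Let $\mathfrak X$ be the associated formal scheme over $\mathcal O_{\C_\ell}$, and let $\nu$ be the map from the pro-\'etale site of its generic fibre to its \'etale site. Put $\mathcal K=R\nu_*\widehat{\mathcal O}^+(i)$. We use two results of $\ell$-adic Hodge theory.
\begin{enumerate}
\item The quotient of $R^q\nu_*\widehat{\mathcal O}^+$ by its $(\zeta_\ell-1)$-torsion is isomorphic to the vector bundle $\Omega^q_{\mathfrak X,\log}$. This is \cite[Theorem 4.11]{CK} combined with \cite[Lemma 6.4]{BMS}.
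\item We have $H^{2i-1}(\mathfrak X,\mathcal K)[1/\ell]=H\otimes\C_\ell$. After inverting $\ell$, the spectral sequence of the truncations of $\mathcal K$ degenerates, with graded pieces $H^{2i-1-q}(X,\Omega^q)\otimes_F\C_\ell(i-q)$ \cite{Scholze,BMS}.
\end{enumerate}
Put $\mathcal K'=\tau^{>i}\mathcal K$ and $Q=H^{2i-1}(\mathfrak X,\mathcal K')$. By (2) and Tate's theorem, $\lambda$ factors through an equivariant $\C_\ell$-linear map $\lambda'\colon Q[1/\ell]\to\C_\ell(-5)$. By (1), up to bounded torsion, $Q$ is an iterated extension of subquotients of finitely generated $\mathcal O_{\C_\ell}$-modules. It therefore has a finitely generated submodule whose quotient is killed by a power of $\ell$. Hence $\lambda'(Q)$ is bounded.

Write $c(\sigma)=\sigma u-u$ as above. Let $Z$ be the special fibre of the closure of $|z|$; it has codimension $i$. The model is Cohen--Macaulay, so $H^a_Z(\mathfrak X,\Omega^q_{\log}/\ell^r)=0$ for $a<i$ and all $r$. Passing to the derived limit, $H^a_Z(\mathfrak X,\Omega^q_{\log})=0$ for $a<i$. By (1), the group $H^k_Z(\mathfrak X,\mathcal K')$ is then killed by $\ell^i$ for $k\leq2i$. Thus the kernel and cokernel of
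\[Q\longrightarrow H^{2i-1}(\mathfrak X\smallsetminus Z,\mathcal K')\]
are killed by $\ell^i$. The generic fibre of $\mathfrak X\smallsetminus Z$ is disjoint from $|z|$. So $u$ defines an element of the target, and hence an element $u'\in\ell^{-i}Q$ of $Q[1/\ell]$. The construction is $G_L$-equivariant and extends the natural map on $H$. Therefore $x(\lambda\circ c)=\lambda'(u')\in\ell^{-i}\lambda'(Q)$.
\end{proof}

\begin{proposition}\label{prop:bounded}
Let $X$ be smooth and projective over a number field $K$, and let $\phi\colon H^{2i-1}(X_{\Qb},\Q_\ell(i))\to V$ be $G_K$-equivariant. There is a norm on the $\Q_\ell$-vector space $\mathbf H$ for which $\phi\circ\AJ\colon A^i(X_{\Qb})_{\hom}\to\mathbf H$ has bounded image.
\end{proposition}
\begin{proof}
Fix an embedding $\Qb\subset\C_\ell$, and let $\lambda\colon V\to\C_\ell(-5)$ be the Hodge--Tate projection. For a cocycle $c\colon G_L\to V$ and $\tau\in G_K$, define
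\[{}^\tau c(\sigma)=\tau c(\tau^{-1}\sigma\tau),\qquad\Phi_c(\tau)=x(\lambda\circ{}^\tau c),\]
where ${}^\tau c$ is restricted to an open subgroup of the decomposition group. For $\sigma\in G_L$, the difference ${}^\sigma c-c$ is the coboundary of $c(\sigma)$. Hence
\[\Phi_c(\tau\sigma)=\Phi_c(\tau)+\lambda(\tau c(\sigma)).\]
This identity shows that $\Phi_c$ is bounded. Since $V$ is irreducible, it also shows that $\Phi_c=0$ only if $c=0$. So $\|c\|=\sup_\tau|\Phi_c(\tau)|$ is a norm on the direct limit of the spaces of cocycles. The coboundaries form a finite-dimensional, hence closed, subspace, and we give $\mathbf H$ the quotient norm.

If an integral cocycle $c$ represents $\AJ(z)$, then ${}^\tau c$ represents $\AJ(\tau z)$. Lemma \ref{lem:local}, applied to $\lambda\phi$, bounds $\|\phi\circ c\|$ independently of $z$.
\end{proof}

\subsection{Heegner cycles}\label{sec:heegner}
Let $Y=Y_1(5)$ and $W^\circ=\E^{10}\times_{\M_{1,1}}Y$. Suppose that the curve $E_y$, for $y\in Y(\Qb)$, has an endomorphism $\sqrt{-D}$. The corresponding \emph{Heegner cycle} is obtained by applying $\varepsilon$ to the product of five copies of the graph of $\sqrt{-D}$, inside the fibre $E_y^{10}\subset W^\circ$. Identify $\Sym^2\bU(1)$ with the trace-free endomorphisms of $\bU$. Then the class of the cycle in its fibre is a nonzero multiple of $(\sqrt{-D})^5\in\bS(5)_y$.

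The $\varepsilon$-part of the compactly supported cohomology of $W^\circ_{\Qb}$ lies in degree $11$. So a Heegner cycle defined over $L$ has an Abel--Jacobi class in $H^1(G_L,H^1_c(Y_{\Qb},\bS(6)))$. In this subsection coefficients are in $\Q_\ell$.

\begin{proposition}\label{prop:heegner}
Let $K$ be a number field, and let $\chi\colon H^1_c(Y_{\Qb},\bS(6))\to V$ be nonzero and $G_K$-equivariant. The images of Heegner cycles under $\chi\circ\AJ$ span an infinite-dimensional subspace of $\mathbf H$.
\end{proposition}
\begin{proof}
Suppose not. After enlarging $K$, their span comes from a finite-dimensional subspace of $H^1(G_K,V)$. Let $\mathbf C$ be the finite-dimensional space of all cocycles $G_K\to V$ representing classes in that subspace.

Let $\Pi=\pi_1(Y_K)$, let $\Pi_0$ be its geometric subgroup, and let $S$ be the stalk of $\bS(5)$. By Poincar\'e duality, $\chi$ is a $G_K$-invariant element of $H^1(\Pi_0,\Hom(S,V))$. Since $\Hom(S,V)$ has no $\Pi_0$-invariants, this element extends to the class of a cocycle $c\colon\Pi\to\Hom(S,V)$. We will show that $c$ is a coboundary on $\Pi_0$, contradicting $\chi\neq0$. For $\alpha\in\Pi$, let $t_\alpha\in S$ be the fifth power of the trace-free part of the action of $\alpha$ on the stalk of $\bU$.

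\emph{Step 1: CM elements.} Let $y$ have complex multiplication by the field $F$, let $L=KF(y)$, and let $s\colon G_L\to\Pi$ be a section defined by $y$. We call the elements of the groups $s(G_L)$ \emph{CM elements}. They form a subset of $\Pi$ which is stable under conjugation.

By the projection formula, a Heegner cycle over $y$ with fibre class $t$ is sent by $\chi\circ\AJ$ to the class of $\sigma\mapsto\pm c(s\sigma)(t)$. An element $\alpha\in s(G_L)$ acts on $H^1(E_y)$ through $F\otimes\Q_\ell$, so $t_\alpha$ is a multiple of $t$. Restriction to a finite extension is injective on $H^1(G_L,V)$. Hence there is $\kappa_\alpha\in\mathbf C$ with
\begin{equation}\label{eq:kappa}
c(s\sigma)(t_\alpha)=\kappa_\alpha(\sigma)\qquad\text{for all }\sigma\in G_L.
\end{equation}
By the theory of complex multiplication $L/KF$ is abelian, so $G_L\supset G_K''$. A cocycle on $G_K$ which vanishes on $G_K''$ takes values in $V^{G_K''}=0$. Thus the supremum over $G_K''$ is a norm on $\mathbf C$. The left side of \eqref{eq:kappa} is uniformly bounded, because $\Pi$ is compact. It follows that the $\kappa_\alpha$ form a bounded subset of $\mathbf C$.

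\emph{Step 2: approximation.} We claim that every $\alpha\in\Gamma_1(5)\subset\Pi_0$ with $(\tr\alpha)^2>4$ is a limit of CM elements. Take an open normal subgroup $N\subset\Pi$ so small that $\tr^2/\det$ avoids $\{0,1,2,3,4\}$ on $\alpha N$. Spread the corresponding cover of $Y_K$ out to a finite \'etale cover over $\mathcal O_K[1/M]$, where $M$ is divisible by $5\ell$ and by the discriminant of $K$. By Chebotarev's theorem for arithmetic schemes \cite{Ser2}, some closed point $v$ has Frobenius conjugate to $\alpha$ in $\Pi/N$. The condition on $\tr^2/\det$ shows that $E_v$ is ordinary. Its canonical lift is a CM point of $Y$, defined together with its endomorphisms over the Witt vectors of the residue field of $v$. A lift of Frobenius gives a CM element conjugate to $\alpha$ modulo $N$. This proves the claim.

Choose CM elements $\alpha_r\to\alpha$. Their images $\sigma_r\in G_K$ tend to $1$. By Step 1,
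\[c(\alpha)(t_\alpha)=\lim_r c(\alpha_r)(t_{\alpha_r})=\lim_r\kappa_{\alpha_r}(\sigma_r)=0.\]

\emph{Step 3: conclusion.} Let $\mathbf G\subset\Hom(S,V)\rtimes\SL_2$ be the Zariski closure of the set of pairs $(c(\alpha),\alpha)$ with $\alpha\in\Gamma_1(5)$. It surjects onto $\SL_2$. As $\Gamma_1(5)$ has no elliptic elements, Step 2 shows that the polynomial map
\[(u,\alpha)\longmapsto\big((\tr\alpha)^2-4\big)\,u(t_\alpha)\]
vanishes on $\mathbf G$. If $(u,1)\in\mathbf G$, comparing a point of $\mathbf G$ with its translate by $(u,1)$ gives $u(t_\alpha)=0$ for general $\alpha\in\SL_2$. These $t_\alpha$ span $S$, so $u=0$. Hence $\mathbf G$ is the graph of an algebraic cocycle of $\SL_2$. Such a cocycle is a coboundary, and therefore so is $c$ on $\Pi_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:criterion}}\label{sec:proofcriterion}
Replace $\X$ with a quasi-projective variety $U$ which is open in a vector bundle over $\X$, with complement of codimension greater than $i$. This changes neither $A^i$ nor $H^{2i-1}$. Choose a smooth projective compactification $X$ of $U$ with simple normal crossings boundary, and let $\iota\colon D\to X$ be the normalisation of the boundary. Choose a smooth projective compactification $W$ of $W^\circ$, and extend the pullback of the given correspondence to a cycle $\Gamma$ on $W\times X$. All of this is defined over a number field $K$.

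Inside $H^{2i-1}(X,\Q(i))$, let $M$ be the image of $H^1_c(\M_{1,1},\bS(6))$ under $\Gamma$, and let $B$ be the image of $\iota_*$. By hypothesis $M\not\subset B$. Since $\mathsf S_{12}$ is irreducible, $M\simeq\mathsf S_{12}(6)$ and $M\cap B=0$. The polarisation defined by an ample class is nondegenerate on every Hodge substructure, and it is Galois-equivariant in $\ell$-adic cohomology. Projecting along $B\oplus(M\oplus B)^\perp$, we obtain a $G_K$-equivariant map
\[\phi\colon H^{2i-1}(X,\Q_\ell(i))\to V\qquad\text{with}\qquad\phi\iota_*=0,\]
such that $\phi\Gamma_*$ is nonzero on $H^1_c(Y_{\Qb},\bS(6))$.

The map $\phi\circ\AJ$ is therefore defined on
\[G=A^i(X)_{\hom}/\iota_*A^{i-1}(D)_{\hom}.\]
Its image $I\subset\mathbf H$ is bounded by Proposition \ref{prop:bounded}, and spans an infinite-dimensional space by Proposition \ref{prop:heegner}. Suppose that $I/\ell$ were finite, and let $\mathbf H_0$ be the span of a set of representatives. Then $I\subset\mathbf H_0+\ell^rI$ for all $r$. Since $I$ is bounded and $\mathbf H_0$ is closed, $I\subset\mathbf H_0$, a contradiction. So $G/\ell$ is infinite. Algebraically trivial cycles form a divisible group, which must map to zero in $I$. So $G$ has infinite rank modulo algebraic equivalence.

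Finally, $A^i(U)=A^i(X)/\iota_*A^{i-1}(D)$, and the same holds modulo algebraic equivalence. The integral cohomology of $X$ and of $D$ is finitely generated. Hence $G\to A^i(U)$ has finitely generated kernel and cokernel, and both conclusions pass to $A^i(U)$.\qed

\section{The Chow ring of $\oM_{g,n}$}

Here we prove Theorem \ref{B} and the first two cases of Theorem \ref{C}, by attaching tails to a pointed curve of genus one.

\subsection{Infinite rank and infinite quotients}
\begin{proposition}\label{prop:genusone}
For $r\geq11$, the stacks $\M_{1,r}$ and $\oM_{1,r}$ have nonzero $\Delta$-classes of degree $11$.
\end{proposition}
\begin{proof}
Pull $\gamma$ back along the dominant map $\M_{1,r}\to\M_{1,11}\subset\E^{10}$. The result $\gamma_r$ is the class of a nonzero form which is holomorphic on a smooth compactification. Such a class is nonzero on every dense open set. It extends to a $\Delta$-class on $\oM_{1,r}$.
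\end{proof}

\begin{proposition}\label{prop:stable}
Let $m=\max(1,11-n)$ and $g>\binom{m+1}2$. Then $\oM_{g,n}$ has a nonzero $\Delta$-class of degree $2m+11$.
\end{proposition}
\begin{proof}
Write $g-1$ as a sum of distinct positive integers $g_1,\dots,g_m$. Let $\mathcal T_k\subset\oM_{g_k,1}$ be the locus of irreducible curves, and let $t_k$ be its $\psi$-class. This class is nonzero in cohomology: it has nonzero degree on $\oM_{1,1}$ if $g_k=1$, and on a fibre of $\M_{g_k,1}\to\M_{g_k}$ otherwise.

Since the genera are distinct, gluing gives a closed embedding $\xi$ of $\M_{1,n+m}\times\prod_k\mathcal T_k$ in an open substack of $\oM_{g,n}$. The $\psi$-classes of $\M_{1,n+m}$ are torsion, so the self-intersection formula reads
\[\xi^*\xi_*\gamma_{n+m}=(-1)^m\,\gamma_{n+m}\,t_1\cdots t_m\neq0.\]
Now extend $\xi_*\gamma_{n+m}$ to $\oM_{g,n}$.
\end{proof}

\subsection{Infinite torsion}
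\begin{theorem}\label{thm:tails}
Let $g\geq2$, $g+n\geq12$ and $\ell\in\{2,3\}$. Then $A^j(\oM_{g,n})/\ell$ is infinite for $j\geq\binom g2+6$. If also $j>3g-3+n$, then $A^j(\oM_{g,n})[\ell]$ is infinite.
\end{theorem}
\begin{proof}
Put $r=g-1+n\geq11$ and $\cP=\M_{1,r}\times(\M_{1,1})^{g-1}$. The Weierstrass presentation of $\M_{1,1}$ gives
\[A^*(\cP)=A^*(\M_{1,r})[t_1,\dots,t_{g-1}]/(12t_1,\dots,12t_{g-1}),\]
where the $t_k$ are the $\psi$-classes of the factors $\M_{1,1}$. Modulo $\ell$, this is a polynomial ring over $A^*(\M_{1,r})/\ell$.

The gluing map $\xi$ is an $S_{g-1}$-torsor over the stratum of curves with a smooth genus one core and $g-1$ smooth, unmarked elliptic tails. Choose an open substack of $\oM_{g,n}$ in which this stratum is closed. There we have
\[\xi^*\xi_*x=\prod_{k=1}^{g-1}(-\psi_k-t_k)\cdot\sum_{s\in S_{g-1}}s^*x.\]
The product is not a zero-divisor modulo $\ell$. Take $x=z\,t_1^{a_1}\cdots t_{g-1}^{a_{g-1}}$, with $z\in A^6(\M_{1,r})$ and fixed distinct exponents $a_k\geq0$ adding up to $j-g-5$. The coefficient of $t_1^{a_1}\cdots t_{g-1}^{a_{g-1}}$ in $\sum s^*x$ is $z$. So $z\mapsto\xi_*x$ is injective modulo $\ell$.

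The group $A^6(\M_{1,r})/\ell$ is infinite by Proposition \ref{prop:genusone} and Theorem \ref{thm:criterion}. Restriction to an open substack is surjective on Chow groups, so $A^j(\oM_{g,n})/\ell$ is infinite. Lemma \ref{lem:torsion} gives the last claim.
\end{proof}

\section{The Chow ring of $\M_{h,n}$}

In genus at least two, the classes of the previous section vanish on the interior. We now construct some that do not. By Theorem \ref{thm:criterion}, the following result implies Theorem \ref{C}(3).

\begin{theorem}\label{thm:open}
There is an integer $h_0$ with the following property. Let $h\geq h_0$ and $n\geq10$. Let $I_1,\dots,I_{10}$ be disjoint subsets of $\{1,\dots,n\}$, with $I_1=\{1\}$ and $a\in I_a$. Then there is a $\Delta$-class $y\in H^{2h+9}(\M_{h,n})$ which is not divisible by $\psi_1$, and whose defining correspondence is invariant under the permutations that preserve each $I_a$.
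\end{theorem}

In \S\S\ref{sec:humbert}--\ref{sec:boundary} we prove a nonvanishing statement in genus two. We deduce the theorem from it in \S\ref{sec:covers}.

\subsection{Humbert classes}\label{sec:humbert}
Let $\A_2$ be the stack of principally polarised abelian surfaces, and $\A_{1,1}$ the locus of products, so that $\M_2=\A_2\smallsetminus\A_{1,1}$. Let $\bH$ be the local system $H^1$ of the universal surface. Let $V_b$ be the representation of $\Sp_4$ of highest weight $(b+10,b)$, and $\bV_b$ its local system. We have the Cartan projection
\[\varpi\colon\bH^{\otimes(10+2b)}\longrightarrow\Sym^{10}\bH\otimes\Sym^b(\textstyle\bigwedge^2\bH)\longrightarrow\bV_b.\]
The branching rule \cite{Lep} for the stabiliser of a symplectic splitting $U\oplus U'$ is
\begin{equation}\label{eq:branch}
V_b=\bigoplus_{r=0}^{10}\bigoplus_{s=0}^b\Sym^{r+s}U\otimes\Sym^{10-r+s}U'.
\end{equation}
In particular, the invariants of $\SL(U')$ form a single copy of $\Sym^{10}U$.

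Let $\N_d$ be the stack of pairs $(A,E)$, where $A\in\A_2$ and $E\subset A$ is an elliptic curve of degree $d$. Write $E'$ for the complementary elliptic curve. The stack $\N_d$ is a smooth surface, and $\nu_d\colon\N_d\to\A_2$ is finite and unramified. We map $\N_d$ to $\M_{1,1}$ by means of $E$. Then $\nu_d^*\bH=\bU\oplus\bU'$. Let $\theta\in\bigwedge^2\bU$ be dual to the restriction of the symplectic form, and define
\[w\colon\bS\to\nu_d^*\bV_b,\qquad w(u)=\varpi(u\otimes\theta^{\otimes b}).\]
The same formula makes sense, up to scale, for any plane $U$. It is nonzero for a Lagrangian plane, hence also on the dense orbit of symplectic planes. So $w$ is an isomorphism onto the $\SL(U')$-invariants. We rescale it by a positive real constant so that it respects the polarisations $\langle\,,\rangle$.

Let $\jmath\colon\A_2\to\A'=\A_2\sqcup\mathcal D$ be the partial compactification by degenerations of torus rank one \cite{Mum2}. The universal elliptic curve $\E$ is a finite \'etale cover of $\mathcal D$. Local coordinates along $\mathcal D$ are $\tau_{11}$, $\tau_{12}$ and $q=e^{2\pi i\tau_{22}}$. If a branch of $\N_d$ approaches $\mathcal D$, then the local monodromy preserves the splitting, so the vanishing cycle lies in one of the two summands. The branch therefore has an equation
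\begin{equation}\label{eq:local}
\tau_{12}=r\tau_{11}+s,\qquad r,s\in\Q.
\end{equation}
Its closure is smooth and meets $\mathcal D$ transversally in a torsion section. Closures of distinct branches are disjoint near $\mathcal D$.

Let $\N_d^+$ be the open part of the normalisation of $\A'$ in $\N_d$ over which $E$ stays smooth. Then $\nu_d\colon\N_d^+\to\A'$ is an immersion of orbifolds, and $\N_d^+\to\M_{1,1}$ is proper. The monodromy around the boundary of $\N_d^+$ lies in $\SL(U')$, so $w$ extends to a map $\bS\to\nu_d^*\jmath_*\bV_b$. Tensoring the Gysin morphism $\nu_{d!}\C\to\C[2]$ with $\jmath_*\bV_b$, we obtain
\[\eta_d=\nu_{d*}(w\gamma)\in H^3_c(\A',\jmath_*\bV_b).\]

\begin{proposition}\label{prop:genustwo}
For every large enough $b$, there is a prime $d$ such that $\eta_d$ has nonzero image in $H^3(\M_2,\bV_b)$.
\end{proposition}

\subsection{Almost orthogonality}
Let $G$ be the compact form of $\Sp_4$, viewed as the group of unitary $2\times2$ quaternionic matrices. Let $G_0=\mathrm{SU}(U)\times\mathrm{SU}(U')$ be its diagonal subgroup. Let $P$ be the orthogonal projection of $V_b$ onto $\Sym^{10}U$; by \eqref{eq:branch}, it is the average over $\mathrm{SU}(U')$.

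\begin{lemma}\label{lem:decay}
For $\alpha\in G\smallsetminus G_0$, the operator norm $\varphi_b(\alpha)=\|P\alpha P\|$ tends to $0$ as $b\to\infty$.
\end{lemma}
\begin{proof}
The function $\varphi_b$ is at most $1$. It is bi-invariant under $G_0$, so it depends only on $|\alpha_{11}|\in[0,1]$. Schur orthogonality gives $\int_G\varphi_b^2\leq11^2/\dim V_b$. Hence $\varphi_b\to0$ in Lebesgue measure on $[0,1]$.

We may assume that $\alpha$ is a real rotation through an angle $t\in(0,\pi/2]$. If $t=\pi/2$, then $\alpha$ sends $\Sym^{10}U$ to $\Sym^{10}U'$, and $\varphi_b(\alpha)=0$. Otherwise we use
\[\varphi_b(\alpha)^2=\|P\alpha^{-1}P\alpha P\|\leq\int_{k\in\mathrm{SU}(U')}\varphi_b(\alpha^{-1}k\alpha)\,dk.\]
For a unit quaternion $k$ we have
\[|(\alpha^{-1}k\alpha)_{11}|^2=\cos^4t+\sin^4t+2\cos^2t\sin^2t\cdot\operatorname{Re}k.\]
The distribution of this quantity is absolutely continuous, so the integral tends to $0$.
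\end{proof}

\begin{lemma}\label{lem:gram}
Fix $d$ and $d'$. As $b\to\infty$, the number $\int_{\A'}\langle\eta_d,\bar\eta_{d'}\rangle$ tends to $0$ if $d\neq d'$, and to a nonzero limit if $d=d'$.
\end{lemma}
\begin{proof}
By the projection formula, this number is the integral of $\langle w\gamma,w\bar\gamma\rangle$ over the refined intersection of the two surfaces, a one-dimensional cycle on $\N_d^+\times_{\A'}\N_{d'}^+$ which does not depend on $b$. In the interior, the fibre product parametrises triples $(A,E_1,E_2)$. A general $A$ in $\N_d$ contains only two elliptic subgroups. So the components are of three kinds, and the first two occur only for $d=d'$.

\emph{The diagonal $E_2=E_1$.} Its contribution is $\int_{\M_{1,1}}\langle\gamma,\bar\gamma\rangle$ times the degree of the normal bundle of $\nu_d$ on a fibre of $\N_d^+\to\M_{1,1}$. The Kodaira--Spencer map identifies $\Omega^1_{\A'}(\log\mathcal D)$ with the symmetric square of the Hodge bundle \cite{FC}. On $\N_d^+$ the Hodge bundle splits as $\omega_E\oplus\omega_{E'}$, and $\nu_d$ is transverse to $\mathcal D$. Hence the conormal bundle is $\omega_E\otimes\omega_{E'}$. A fibre is a compact modular curve for $E'$, on which this bundle has positive degree. The contribution is nonzero and independent of $b$.

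\emph{The surface $E_2=E_1'$.} Here the images of the two maps $w$ are distinct summands of \eqref{eq:branch}. They are orthogonal, so the contribution is zero.

\emph{Finitely many curves.} These lie over $\A_2$, by \eqref{eq:local}. The contribution of such a curve is a fixed linear function of the flat pairing $\langle w_1(\cdot),w_2(\cdot)\rangle$ between $\Sym^{10}\bU_1$ and $\Sym^{10}\bU_2$. Evaluate the pairing at one point. The planes $U_1\neq U_2$ are Hodge substructures of $H^1(A,\mathbb R)$, so some Hodge isometry $\alpha\in\mathrm U(2)\subset G$ takes $U_1$ to $U_2$. Then $w_2=\alpha w_1\alpha^{-1}$, and the pairing has norm at most $\varphi_b(\alpha)$. It tends to $0$ by Lemma \ref{lem:decay}.
\end{proof}

\subsection{Moving off the boundary}\label{sec:boundary}
\begin{lemma}\label{lem:boundary}
For any $b$ and any $51$ values of $d$, some linear combination of the classes $\eta_d$, with coefficients not all zero, comes from $H^3_c(\M_2,\bV_b)$.
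\end{lemma}
\begin{proof}
We first restrict to $\mathcal D$, or rather to its cover $\E$. The sheaf $\jmath_*\bV_b$ pulls back to the local system $\mathbb F$ whose stalk $F$ is the space of invariants of a nontrivial unipotent element of $\SL(U')$. By \eqref{eq:branch}, every irreducible representation of $\SL(U)$ occurs at most $11$ times in $F$. Let $\rho\colon\E\to\M_{1,1}$ be the projection. The fundamental group of a fibre acts unipotently on $F$, so $R^q\rho_*\mathbb F$ is computed by Lie algebra cohomology. It is the local system of a subquotient of $F\otimes\bigwedge^qU$. The Leray spectral sequence gives an exact sequence
\[H^2_c(\M_{1,1},R^1\rho_*\mathbb F)\longrightarrow H^3_c(\E,\mathbb F)\longrightarrow H^1_c(\M_{1,1},R^2\rho_*\mathbb F).\]
Only trivial summands contribute to the first term, so its dimension is at most $11$.

By transversality, the restriction of $\eta_d$ to $\E$ is the pushforward of $w\gamma$ from a torsion multisection $\Sigma$. On $\Sigma$, the curve $E$ is isogenous to the fibre of $\rho$. So the image of $\eta_d$ in the last term is induced by a map of local systems
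\[(\rho|_\Sigma)_*(\rho|_\Sigma)^*\bS\longrightarrow R^2\rho_*\mathbb F.\]
The source becomes a sum of copies of $\bS$ on a finite cover, so this map lands in the $\bS$-isotypic part. That part has $H^1_c$ of dimension at most $33$. Thus the restrictions of all the $\eta_d$ to $\mathcal D$ lie in a space of dimension at most $44$.

The combinations which vanish on $\mathcal D$ therefore form a space of coefficients of dimension at least $7$. Lift them linearly to $H^3_c(\A_2,\bV_b)$. By \eqref{eq:branch} and the K\"unneth formula, only the summands $\Sym^{10}U$ and $\Sym^{10}U'$ contribute to $H^3_c(\M_{1,1}\times\M_{1,1},\bV_b)$. So $H^3_c(\A_{1,1},\bV_b)$ has dimension at most $6$. Some nonzero vector of coefficients thus has a lift which vanishes on $\A_{1,1}$, and this lift comes from $H^3_c(\M_2,\bV_b)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:genustwo}]
Let $d$ range over the first $51$ primes. By Lemma \ref{lem:gram}, the matrix with entries $\int\langle\eta_d,\bar\eta_{d'}\rangle$ is invertible for all large $b$. So the combination given by Lemma \ref{lem:boundary} pairs nontrivially with some $\bar\eta_d$. That combination has compact support in $\M_2$. Hence $\bar\eta_d$, and with it $\eta_d$, is nonzero on $\M_2$.
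\end{proof}

\subsection{Proof of Theorem \ref{thm:open}}\label{sec:covers}
Put $b=h-2$. Take $h_0\geq3$ so large that Proposition \ref{prop:genustwo} applies, and let $d$ be the prime it provides.

\subsubsection{The correspondence}
Let $\mathcal U\subset\oM_{h,n}$ be the open substack of irreducible curves of geometric genus at least two. Let $\mathcal H$ be the stack of maps $f\colon C\to E$ of degree $d$, where $(C,x_1,\dots,x_n)\in\mathcal U$, the curve $E$ is elliptic, and $f(x_1)=0$. A stable map to an elliptic curve has a stable source, so $\mathcal H\to\M_{1,1}\times\mathcal U$ is proper.

The cotangent complex of $f$ is the sheaf $\Omega_f$, which has finite length. Since $C$ is a Gorenstein curve, $\operatorname{Ext}^2(\Omega_f,\mathcal O_C)=0$. So $\mathcal H$ is smooth, of dimension $2h-2+n$.

Define $e=(e_1,\dots,e_{10})\colon\mathcal H\to\E^{10}$ by taking norms of line bundles of degree zero:
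\[e_a=\operatorname{Nm}_f\Big(\omega_C^{-|I_a|}\big((2h-2)\textstyle\sum_{k\in I_a}x_k\big)\Big)\in\operatorname{Pic}^0(E)=E.\]
The pushforward of $[\mathcal H]$ to $\E^{10}\times\mathcal U$ has codimension $h+10$ and has the required invariance. Its closure defines a $\Delta$-class $\bar y\in H^{2h+9}(\oM_{h,n})$. Let $y$ be its restriction to $\M_{h,n}$.

\subsubsection{Restriction to genus two}
Let $\xi\colon\M_{2,n+2b}\to\mathcal U$ glue the last $2b$ markings in pairs $(p_s,q_s)$. Let $\cC\to\M_2$ be the universal curve, so that $\M_{2,n+2b}$ is open in the fibre power $\cC^{n+2b}$.

As $d$ is prime, a map of degree $d$ from a smooth curve of genus two to $E$ does not factor through a nontrivial isogeny. Such maps, up to translation, are therefore parametrised by $\nu_d^{-1}(\M_2)$. It follows that $\xi^{-1}(\mathcal H)$ is cut out in $\N_d\times_{\A_2}\M_{2,n+2b}$ by the $b$ divisors
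\[D_s=\{f(p_s)=f(q_s)\}.\]
These involve disjoint pairs of points, so their intersection has dimension $n+b+2=\dim\mathcal H-b$. Since $\mathcal H$ is smooth, $\xi^![\mathcal H]=\prod_s[D_s]$. Both $e$ and the $D_s$ extend over $\cC^{n+2b}$. Thus $\xi^*\bar y$ is the restriction of the $\Delta$-class
\[y'=\nu_{d*}\Big(e^*\gamma\cdot\prod_s[D_s]\Big)\in H^{2b+13}(\cC^{n+2b}).\]

Suppose now that $y$ is divisible by $\psi_1$. By (P1)--(P3), the class $\bar y$ is the sum of a multiple of $\psi_1$ and of pushforwards along the gluing maps of the boundary divisors. The divisors of reducible curves do not meet $\mathcal U$. By the excess intersection formula, a pushforward from $\oM_{h-1,n+2}$ pulls back along $\xi$ to a sum of pure classes multiplied by the classes $\psi_{p_s}+\psi_{q_s}$. Applying (P1) and (P2) to $\M_{2,n+2b}\subset\cC^{n+2b}$, we find that $y'$ lies in the ideal $J\subset H^*(\cC^{n+2b})$ generated by the $\psi$-classes and the diagonals. We now show that it does not.

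\subsubsection{End of the proof}
Let $\M_2'\to\M_2$ be the finite \'etale cover which marks a Weierstrass point. Let $\cC'$ be its universal curve, and $\mathsf W$ the Weierstrass section. Put $m=10+2b$. Define
\[\varrho\colon H^{m+3}(\cC^{n+2b})\longrightarrow H^3(\M_2',\bV_b)\]
in three steps.
\begin{enumerate}
\item Pull back to $(\cC')^m$ by placing $x_{11},\dots,x_n$ on $\mathsf W$.
\item Project to the part which is anti-invariant under each of the $m$ hyperelliptic involutions. This part is $H^3(\M_2',\bH^{\otimes m})$.
\item Apply $\varpi$.
\end{enumerate}

We claim that $\varrho(J)=0$. The quotient of $\cC'$ by its involution is a $\mathbb P^1$-bundle, and $\operatorname{Pic}(\M_2')_\Q=0$. So, after the first step, each generator of $J$ becomes a diagonal $\delta_{jk}$ or a multiple of some $\mathsf W_j$. Any class divisible by $\mathsf W_j$ is invariant under the $j$-th involution, and is killed in the second step.

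Consider the pushforward of a class $x$ from $\delta_{jk}$. Only the part of $x$ which is invariant under the involution of the diagonal factor can survive the second step. That part has the form $x_0+\mathsf Wx_1$, with $x_0$ and $x_1$ pulled back from the other factors. So we are left with $\delta_{jk}\cdot x_0$, whose anti-invariant part has coefficients in the image of a map $\bH^{\otimes(m-2)}\to\bH^{\otimes m}$. It is killed by $\varpi$, because $\bV_b$ does not occur in $\bH^{\otimes(m-2)}$. This proves the claim.

On the other hand, $\varrho(y')$ is the pushforward along $\nu_d$ of the image of $\gamma$ under a map of local systems $\bS\to\bH^{\otimes m}\to\bV_b$. We compute the first arrow on a fibre. It sends $u$ to the K\"unneth component of $e^*u\cdot\prod_s[D_s]$ which has degree one in every factor. Among the terms of this product, only $e_a$ depends on $x_a$, and it does so through $(2h-2)f(x_a)$. The component of $[D_s]$ in $H^1\otimes H^1$ is a nonzero multiple of $\theta$. So $u$ is sent to a nonzero constant multiple of $u\otimes\theta^{\otimes b}$.

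Thus $\varrho(y')$ is a nonzero multiple of the pullback of $\eta_d$ to $\M_2'$. It is nonzero by the choice of $d$, and so $y'\notin J$.\qed

\section{The Chow ring of $\M_g$}

We now remove the markings, by turning them into branch points of a cyclic cover.

\begin{theorem}\label{thm:smooth}
Let $h_0$ be as in Theorem \ref{thm:open}. Let $\ell\geq11$ be a prime and $g\geq\max(h_0^2,4\ell^2)$. Then $A^j(\M_g)/\ell$ and $A^j(\M_g)[\ell]$ are infinite for every $j>3g-3$.
\end{theorem}

\subsection{Cyclic covers}
Set $n_1=1$, and $n_a=2$ for $4\leq a\leq\ell-1$. There are unique $n_2,n_3\in\{2,\dots,\ell+1\}$ such that
\[n:=\sum_an_a\equiv2-2g,\qquad\sum_aan_a\equiv0\pmod\ell.\]
We have $\ell<n<4\ell$. The equation
\[2g-2=\ell(2h-2)+n(\ell-1)\]
defines an integer $h$, and $h>g/(2\ell)\geq\sqrt g\geq h_0$.

Let $\cZ$ be the stack of smooth curves of genus $g$ with a faithful action of $\mu_\ell$, whose quotient has genus $h$ and has $n_a$ branch points of local monodromy $a$. It is nonempty by the second congruence, and smooth of dimension $3h-3+n$. The quotient curve defines a proper, quasi-finite and surjective morphism
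\[\cZ\longrightarrow\Big[\M_{h,n}\Big/\prod_aS_{n_a}\Big].\]
Let $\mathbb L$ be the cotangent line at the unique fixed point of type $1$, and let $\cP\to\cZ$ be the associated $\Gm$-torsor. We have $\ell c_1(\mathbb L)=\psi_1$. Let $\cZ'\subset\cZ$ be the open substack where the curve has no automorphisms besides $\mu_\ell$, and let $P'$ be its preimage in $\cP$. Since $\mu_\ell$ acts faithfully on $\mathbb L$, the stack $P'$ is a smooth variety.

\begin{lemma}\label{lem:cyclic}
The group $A^{h+5}(P')/\ell$ is infinite.
\end{lemma}
\begin{proof}
Apply Theorem \ref{thm:open}, taking for $I_a$ the set of branch points of type $a$, for $1\leq a\leq10$. This is where we need $\ell\geq11$. The class $y$ descends to the quotient by $\prod S_{n_a}$, and pulls back to a $\Delta$-class on $\cZ$. By the projection formula it is still not divisible by $\psi_1$. By the Gysin sequence its pullback to $\cP$ is nonzero.

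This class has degree $2i-1$ with $i=h+5$. By \S\ref{sec:delta}, it stays nonzero on $P'$ provided that $\cZ\smallsetminus\cZ'$ has codimension greater than $h-1$. Let a curve in $\cZ\smallsetminus\cZ'$ have automorphism group $G$, so that $|G|\geq2\ell$. Suppose that its quotient by $G$ has genus $h'$ and $n'$ branch points. The Riemann--Hurwitz formula gives
\[2h'-2+\frac{n'}2\leq\frac{2g-2}{|G|}\leq\frac{2g-2}{2\ell}.\]
Such curves therefore move in dimension at most
\[3h'-3+n'\leq\frac{2g-2}\ell+1=2h-1+n-\frac n\ell.\]
The codimension is at least $h-2+n/\ell>h-1$. We conclude by Theorem \ref{thm:criterion}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:smooth}}
Let $\M'\subset\M_g$ be the open substack of curves with at most $\ell$ automorphisms. The forgetful map $\iota\colon\cZ'\to\M'$ is finite, unramified, and bijective on automorphism groups. It is also injective on points: only one type of fixed point occurs exactly once, and this determines the identification of the automorphism group with $\mu_\ell$. So $\iota$ is a closed embedding. Let $c$ be its codimension. The fibres of its normal bundle are the sums of the nontrivial eigenspaces of $\mu_\ell$ on $H^1(C,T_C)$.

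We have $\cZ'=[P'/\Gm]$, with $\mu_\ell\subset\Gm$ acting trivially. The map
\[\pi\colon P'\times B\mu_\ell=[P'/\mu_\ell]\longrightarrow\cZ'\]
is a $\Gm$-torsor, so $\pi^*$ is surjective on Chow rings. Moreover,
\[A^*(P'\times B\mu_\ell)/\ell=\big(A^*(P')/\ell\big)[t].\]
In this ring, the top Chern class $\mathsf e$ of the normal bundle is a polynomial of degree $c$ in $t$. Its leading coefficient is a product of nonzero weights, hence a unit. So $\mathsf e$ is not a zero-divisor.

Let $j>3g-3$. Since $\dim\cZ\geq h+5$, the integer $k=j-c-h-5$ is positive. Given $z\in A^{h+5}(P')$, choose $x\in A^{j-c}(\cZ')$ with $\pi^*x=zt^k$. Then
\[\pi^*\iota^*\iota_*x=\mathsf e\cdot zt^k.\]
By Lemma \ref{lem:cyclic}, the right side takes infinitely many values modulo $\ell$. Hence $A^j(\M')/\ell$ is infinite. So is $A^j(\M_g)/\ell$, which surjects onto it. Lemma \ref{lem:torsion} shows that $A^j(\M_g)[\ell]$ is infinite as well.\qed

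\end{document}
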